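\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{nul}[thm]{}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{exm}[thm]{Example}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Cyc}{\mathcal{C}}
\newcommand{\Dbl}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\vp}{\varphi}
\newcommand{\hA}{\widehat{A}}
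\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\len}{len}

\title[Dualizable cyclotomic spectra]{Dualizable cyclotomic spectra, crystalline representations, and cusp forms of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A dualizable $p$-complete cyclotomic spectrum gives rise to crystalline representations of the Galois group of $\QQ_p$. We prove that not every crystalline representation occurs, and in rank two we locate those that do, up to a logarithmic error. It follows that no cusp form of level one descends to the sphere spectrum, and that the Kuga--Sato variety of Ramanujan's $\Delta$ has no lift to the sphere, not even a noncommutative one.
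\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}

\section{Summary}

We show that a motive over the integers need not descend to the sphere spectrum, even with rational coefficients. The obstruction lies in the difference between cyclotomic spectra and cyclotomic complexes.

Kaledin \cite{KalICM,Kal} proposed that cyclotomic complexes should be the base change of cyclotomic spectra along $\Sph\to\ZZ$, and he identified them with filtered Dieudonn\'e modules. Barwick and Glasman \cite{BG} gave a precise form to this base change. The objects that arise from smooth and proper categories are the \emph{dualizable} ones, so one wants to know which filtered Dieudonn\'e modules come from dualizable cyclotomic spectra. Since $\Sph\to\ZZ$ is a rational equivalence, and remains one on algebraic $K$-theory, one might expect that up to isogeny all the weakly admissible ones do. This turns out to be false.

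Fix a prime $p$, and let $v$ be the valuation with $v(p)=1$. The argument has four steps.
\begin{enumerate}
\item To a dualizable $p$-complete cyclotomic spectrum $N$ we attach a weakly admissible filtered $\vp$-module $D(N)$ over $\QQ_p$. By Colmez--Fontaine \cite{CF}, this is the same as a crystalline representation. Base change to cyclotomic complexes is fully faithful up to isogeny. We call a filtered $\vp$-module \emph{spherical} if it is a direct summand of some $D(N)$.
\item We extend scalars to connective $K$-theory. This gives a module with a Frobenius over a regular ring of dimension $3$, and the Frobenius forces its reflexive hull to be \emph{free}. So a spherical module has a $q$-analogue of a strongly divisible lattice (Th.~\ref{thm:qdiv}). Unlike the existence of a strongly divisible lattice, this is a real restriction.
\item In the other direction, we build dualizable cyclotomic spectra from infinite smash products of representation spheres, and we deform them (Th.~\ref{thm:lift}). The permitted deformations are measured by $e(n)$, the least $e\geq0$ such that $p^e$ annihilates the spectrum $\tau_{[1,n]}\Sph_p$.
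\item In rank two, we compute both conditions and find that they nearly meet.
\end{enumerate}

\begin{thmA}
Let $D$ be a weakly admissible filtered $\vp$-module of rank two over a finite extension of $\QQ_p$, with Hodge jumps $0$ and $w\geq1$. Let $a$ be the trace of $\vp$, and put $m=\lfloor(w-1)/(p-1)\rfloor$.
\begin{enumerate}
\item If $v(a)=0$ or $v(a)\geq e(2w-1)$, then $D$ is spherical.
\item If $0<v(a)<m-\frac{p}{p-1}\,v\bigl(\binom{w}{m}\bigr)$, then $D$ is not spherical.
\end{enumerate}
\end{thmA}

Mathew \cite{MatExp} proved that $e(n)=n/(2p-2)+O(1)$, and $v\bigl(\binom wm\bigr)\leq\log_pw$. So both thresholds are $w/(p-1)+O(\log w)$. At the prime $2$ the condition is strong enough to conflict with the Ramanujan--Petersson bound.

\begin{thmB}
Let $f$ be a cuspidal eigenform of level one and any weight. Then the filtered $\vp$-module of its $2$-adic Galois representation is not spherical.
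\end{thmB}

Here the representation is the sum of the $\lambda$-adic ones over all $\lambda\mid2$. For $f=\Delta$ we draw the geometric consequence.

\begin{thmC}
Let $W$ be the Kuga--Sato elevenfold of level $3$, a smooth projective scheme over $\ZZ_2$. There is no smooth and proper stable $\infty$-category $C$ over the $2$-adic sphere $\Sph_2$ such that $\Perf(W)$ is a semiorthogonal component of $C\otimes_{\Sph_2}\ZZ_2$. The noncommutative motive of $W$ is not even a rational summand of the base change of a dualizable motive over $\Sph_2$.
\end{thmC}

\subsection*{Earlier work}
We use the description of cyclotomic spectra due to Nikolaus--Scholze \cite{NS}, which agrees with that of \cite{BG} for bounded below objects. Our model for cyclotomic complexes is the category of modules over $\ZZ_p$ with its trivial cyclotomic structure; no comparison with other models is needed. The finiteness argument of Lm.~\ref{lem:perfect} follows Antieau--Mathew--Nikolaus \cite{AMN} and Mathew \cite{MatKal}. Full faithfulness up to isogeny is close in spirit to the Beilinson fiber square \cite{AMMN}.

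A lift to the sphere, or to a truncated Brown--Peterson spectrum, is known to force degeneration of spectral sequences in characteristic $p$ \cite{MatKal,Dev}, and a lift to $\ZZ_p$ is not enough for this \cite{Pet}. Those are torsion phenomena. As far as we know, the obstruction found here is the first that depends only on the rational motive. A different scarcity of dualizable motives is Ramzi's theorem that localizing motives are not compactly generated \cite{Ram}.

The link between $\ku$ and $q$-deformed Hodge filtrations is developed by Wagner \cite{Wag}, building on work of Raksit and Devalapurkar. Wagner also shows that such filtrations cannot be chosen functorially on all smooth algebras. The power series $\Pi$ of \S\ref{sec:cusp} comes from Berger--Li--Zhu \cite{BLZ}, who used the integrality of a truncation of $a\Pi^w$ to construct Wach modules. What is new here is that this integrality is \emph{necessary} for descent to the sphere.

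\subsection*{Future work}
We do not close the logarithmic gap in Th.~A, and in higher rank we have a necessary condition and a sufficient one but no classification. Th.~B suggests a question that we cannot answer: is every dualizable motive over the integral sphere of Tate type? This would agree with the familiar expectation for motives over $\FF_1$.

\section{Frobenius modules}\label{sec:frob}

\begin{ntn}\label{ntn:A}
Put $\Lambda=\ZZ_p[[x]]$ and $Q=p+x^{p-1}$, and let $\vp$ be the endomorphism of $\Lambda$ with $\vp(x)=Qx$. Consider the graded ring
\[A=\Lambda[\beta,t]/(\beta t-x),\qquad |\beta|=2,\quad|t|=-2.\]
It is regular and graded local of dimension $3$, with maximal ideal $\fm=(p,\beta,t)$. All modules will be graded. We write $\fa=(p,\beta)$.

We have $A[1/t]=\Lambda[t^{\pm1}]$, so an $A[1/t]$-module is a pair of $\Lambda$-modules, one for each parity. The ideal $\fa$ generates the maximal ideal $(p,x)$ there. Extend $\vp$ to
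\[\vp\colon A\to A[1/t],\qquad\vp(\beta)=\beta,\quad\vp(t)=Qt.\]
Write $\vp^*M$ for the base change of an $A$-module $M$, and $\vp^*_iM$ for the $i$-th $\Tor$.
\end{ntn}

The map $\vp$ is not flat, since it carries $\fm$ into an ideal of height two.

\begin{lem}\label{lem:length}
\begin{enumerate}
\item One has $\vp_i^*=0$ for $i\geq2$. In particular, $\vp^*_1$ is left exact.
\item If $M$ is finitely generated and killed by a power of $\fa$, then
\[\len\vp^*M-\len\vp^*_1M=\len M[1/t],\]
where lengths are taken over $A[1/t]$.
\end{enumerate}
\begin{proof}
Let $A'=\ZZ_p[[x,y]][t^{\pm1}]$, and define $A\to A'$ by $\beta\mapsto xt^{-1}$ and $t\mapsto yt$. This local map carries $p,\beta,t$ to a regular sequence, so it is flat. Its composite with the quotient by the nonzerodivisor $y-Q$ is $\vp$. This gives (1).

Both sides of (2) are additive, and $M$ has a finite filtration by shifts of $A/\fa=\FF_p[t]$ and $A/\fm$. The Koszul complexes show that the three lengths are $1,0,1$ for $A/\fa$ and $1,1,0$ for $A/\fm$.
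\end{proof}
\end{lem}

\begin{dfn}
A \emph{Frobenius module} is a finitely generated $A$-module $M$ with $\vp_1^*M=0$, together with an isomorphism $\vp^*M\cong M[1/t]$.
\end{dfn}

\begin{prp}\label{prp:homology}
Suppose $K$ is a perfect complex of $A$-modules with an equivalence between its derived base change along $\vp$ and $K[1/t]$. Then each homology module of $K$ is a Frobenius module.

The same holds for $\pi_*K$ if $K$ is a perfect module over an $E_\infty$-ring $\mathbf{A}$ with $\pi_*\mathbf{A}=A$, and $\vp$ is realized by an $E_\infty$-map $\mathbf{A}\to\mathbf{A}[1/t]$.
\begin{proof}
In either case let $M$ be the total homology of $K$. By Lm.~\ref{lem:length}(1), the K\"unneth spectral sequence reduces to an exact sequence
\begin{equation}\label{eqn:kunneth}
0\to\vp^*M\to M[1/t]\to\vp_1^*M\to0,
\end{equation}
in which the last map shifts degree by one. If a power of $\fa$ kills $M$, then
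\[\len\vp^*M+\len\vp_1^*M=\len M[1/t].\]
Comparing with Lm.~\ref{lem:length}(2), we find $\vp_1^*M=0$.

In general, since $\vp$ fixes $p$ and $\beta$, the given equivalence passes to the tower of Koszul objects $K/(p^n,\beta^n)$. The case just treated applies to each of them. As $A$ is noetherian, their homology modules form a tower that is pro-isomorphic to $\{M/\fa^nM\}$. So $\vp^*M\to M[1/t]$ induces a pro-isomorphism on $\fa$-adic quotients. Finitely generated $\Lambda$-modules are $(p,x)$-complete, so this map is an isomorphism. Now \eqref{eqn:kunneth} gives $\vp_1^*M=0$.
\end{proof}
\end{prp}

\begin{prp}\label{prp:free}
Suppose $M$ is a Frobenius module.
\begin{enumerate}
\item The element $t$ is a nonzerodivisor on $M$.
\item The dual $M^*=\Hom_A(M,A)$ is a Frobenius module, and so is the kernel of any morphism of Frobenius modules.
\item If $M$ is reflexive, then it is free.
\end{enumerate}
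\begin{proof}
(1) We have $\vp^*(M/\fa^nM)\cong(M/\fa^nM)[1/t]$, so $\vp_1^*(M/\fa^nM)=0$ by Lm.~\ref{lem:length}(2). Since $\vp_1^*$ is left exact and $\vp_1^*(A/\fm)\neq0$, the ideal $\fm$ is not associated to $M/\fa^nM$. Hence $t$ is injective on $M/\fa^nM$ for every $n$, and therefore on $M$.

(2) Apply Pr.~\ref{prp:homology} to $\mathrm{RHom}_A(M,A)$ and to the cone of the morphism.

(3) Let $F_\bullet$ be a minimal free resolution of $M$. Then $\vp^*F_\bullet$ is a resolution of $M[1/t]$, and it is minimal because $\vp(\fm)\subset(p,x)$. Reflexive modules over the two-dimensional regular local ring $\Lambda$ are free. So $M[1/t]$ is free, and $F_\bullet$ has length zero.
\end{proof}
\end{prp}

\section{Dualizable cyclotomic spectra}\label{sec:dbl}

\begin{ntn}
From now on spectra and smash products are $p$-completed, except where we explicitly invert $p$. Let $\TT$ be the circle group. Let $\Cyc$ be the symmetric monoidal $\infty$-category of bounded below cyclotomic spectra: these are bounded below spectra $X$ with a $\TT$-action and an equivariant map $\vp\colon X\to X^{tC_p}$. Let $\Dbl\subset\Cyc$ be the full subcategory of dualizable objects. A connective $E_\infty$-ring is regarded as an algebra in $\Cyc$ with the trivial cyclotomic structure.
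\end{ntn}

\begin{rec}\label{rec:NS}
We use the following facts from \cite{NS}.
\begin{itemize}
\item The mapping spectrum $\Hom(X,Y)$ in $\Cyc$ is the equalizer of two maps $\Hom_{\TT}(X,Y)\rightrightarrows\Hom_{\TT}(X,Y^{tC_p})$ \cite[Pr.~II.1.5]{NS}.
\item One has $(X^{tC_p})^{h\TT}\simeq X^{t\TT}$ \cite[Lm.~II.4.2]{NS}. So $\TC(X)=\Hom(\Sph,X)$ is the fiber of $\vp-\mathrm{can}\colon X^{h\TT}\to X^{t\TT}$.
\item Tate constructions commute with limits of towers whose layers become arbitrarily highly connected (see \cite[Lm.~I.2.6]{NS}).
\end{itemize}
We also use that $\TC(X)$ is $(n-1)$-connective when $X$ is $n$-connective \cite[\S2]{CMM}.
\end{rec}

\begin{nul}
By Lubin--Tate theory, $\ku$ has a complex orientation $t$ whose $p$-series is $pt+\beta^{p-1}t^p$. Thus $\pi_*\ku^{h\TT}=A$ and $\pi_*\ku^{t\TT}=A[1/t]$. The Frobenius of a trivial cyclotomic ring sends $t$ to $[p](t)$, so on these rings it is the map $\vp$ of Nt.~\ref{ntn:A}. Likewise $\pi_*\ZZ_p^{h\TT}=\ZZ_p[t]$, with $\vp(t)=pt$.
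\end{nul}

\begin{lem}\label{lem:perfect}
Suppose $N\in\Dbl$, and let $R$ be $\ZZ_p$ or $\ku$. Then $N\otimes R$ lies in the thick subcategory generated by $R$ among $R$-modules with $\TT$-action. The $R^{h\TT}$-module $P_R(N)=(N\otimes R)^{h\TT}$ is perfect, and the Frobenius induces an equivalence
\[P_R(N)\otimes_{R^{h\TT},\vp}R^{t\TT}\simeq P_R(N)[1/t].\]
\begin{proof}
The spectrum $N$ is bounded below with finite mod $p$ homology, so $N\otimes R$ is a perfect $R$-module. For an even $E_\infty$-ring $R$ with regular noetherian homotopy of finite dimension, every $\TT$-action on a perfect $R$-module lies in the thick subcategory generated by the unit \cite[Th.~2.15]{AMN}. Consequently $P_R$ takes perfect values, it is symmetric monoidal, and $(N\otimes R)^{t\TT}=P_R(N)[1/t]$. The displayed map is a symmetric monoidal transformation on a category in which every object is dualizable, so it is an equivalence.
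\end{proof}
\end{lem}

\begin{cnstr}
By Pr.~\ref{prp:homology}, the homotopy of $P_{\ku}(N)$ is a Frobenius module, and so is that of $P_{\ku}(N)/\beta=P_{\ZZ_p}(N)$. In particular $\pi_*P_{\ZZ_p}(N)[1/p]$ has no $t$-torsion, so it is free over $\QQ_p[t]$. Put
\[D(N)=\pi_0P_{\ZZ_p}(N)[1/t,1/p],\qquad\Fil^iD(N)=t^i\pi_{2i}P_{\ZZ_p}(N)[1/p].\]
The rule $\vp(t^iy)=p^it^i\vp(y)$ defines an automorphism of $D(N)$. So $D(N)$ is a filtered $\vp$-module over $\QQ_p$, with
\[\mathrm{gr}^iD(N)=\pi_{2i}(N\otimes\ZZ_p)[1/p].\]
The odd homotopy is recorded by $D(\Sigma N)$.
\end{cnstr}

\begin{dfn}
A filtered $\vp$-module over $\QQ_p$ is \emph{spherical} if it is a direct summand of $D(N)$ for some $N\in\Dbl$. A filtered $\vp$-module with coefficients in a finite extension $E/\QQ_p$ is spherical if it is so after forgetting the action of $E$.
\end{dfn}

\begin{prp}\label{prp:isogeny}
For $N,N'\in\Dbl$, base change induces an equivalence
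\[\Hom(N,N')[1/p]\simeq\Hom_{\ZZ_p}(N\otimes\ZZ_p,N'\otimes\ZZ_p)[1/p].\]
Every morphism of filtered $\vp$-modules $D(N)\to D(N')$ is induced by an element of $\pi_0\Hom(N,N')[1/p]$.
\begin{proof}
Put $X=N^\vee\otimes N'$. Before inverting $p$, the map has fiber $\TC(X\otimes\tau_{\geq1}\Sph)$. By the connectivity estimate of \ref{rec:NS}, each homotopy group of the fiber agrees with that of $\TC(X\otimes\tau_{[1,n]}\Sph)$ for large $n$. This is killed by a power of $p$, which proves the first claim.

The group $\pi_0\TC(X\otimes\ZZ_p)[1/p]$ surjects onto the $\vp$-invariants of $\Fil^0D(X)$. Since $P_{\ZZ_p}$ is symmetric monoidal with rationally free homotopy, $D(X)$ is the sum of the internal homs from $D(N)$ to $D(N')$ and from $D(\Sigma N)$ to $D(\Sigma N')$. The second claim follows.
\end{proof}
\end{prp}

We next show that $P_{\ku}(N)$ becomes a constant family once $p$ is inverted and $\beta$ is made infinitesimal. This is the point at which we use that $N$ is defined over the sphere.

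\begin{ntn}
Let $\hA$ be the graded $\beta$-adic completion of $A[1/p]$. It is flat over $A$, and $\hA[1/t]=\QQ_p[[x]][t^{\pm1}]$. For a filtered $\vp$-module $D$, equip $D[[x]]=D\otimes\QQ_p[[x]]$ with the diagonal Frobenius and the filtration
\[\Fil^i(D[[x]])=\sum_{j\geq0}x^j(\Fil^{i-j}D)[[x]].\]
Note that $Q$ is a unit of $\QQ_p[[x]]$.
\end{ntn}

\begin{prp}\label{prp:constant}
Suppose $N\in\Dbl$, and let $M$ be the even part of $\pi_*P_{\ku}(N)$. Then $M\otimes_A\hA$ is free, and there is a natural Frobenius-equivariant isomorphism
\[(M\otimes_A\hA[1/t])_0\cong D(N)[[x]]\]
that carries $t^i(M\otimes_A\hA)_{2i}$ onto $\Fil^i$ for every $i$.
\begin{proof}
For a connective $E_\infty$-ring $R$ whose homotopy groups are finitely generated over $\ZZ_p$, put
\[N^\sharp_R=\lim_n\,(N\otimes\tau_{\leq n}R)^{h\TT}[1/p].\]
This has a natural Frobenius map to the corresponding limit of Tate constructions. If $R\to R'$ is a rational equivalence, then the cofiber of $\tau_{\leq n}R\to\tau_{\leq n}R'$ is killed by a power of $p$, so both limits are unchanged. If $R$ is an algebra over $R_0\in\{\ZZ_p,\ku\}$, then Lm.~\ref{lem:perfect} gives $N^\sharp_R\simeq P_{R_0}(N)\otimes_{R_0^{h\TT}}\Sph^\sharp_R$.

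Apply this to the maps $\ZZ_p\to\ZZ_p\otimes\ku\leftarrow\ku$, the second of which is a rational equivalence. We have $\pi_*\Sph^\sharp_{\ku}=\hA$. So we obtain a Frobenius-equivariant isomorphism
\[\pi_*P_{\ku}(N)\otimes_A\hA\cong\pi_*P_{\ZZ_p}(N)[1/p]\otimes_{\QQ_p[t]}\hA.\]
On the right, $\QQ_p[t]\to\hA$ commutes with Frobenius and sends $t$ to a complex orientation of $\ku[1/p]$, that is, to $t$ times a unit of $\QQ_p[[x]]$. The right side is free. Inverting $t$ gives $D(N)[[x]]$ in degree $0$, and the description of the filtration follows from $\beta t=x$.
\end{proof}
\end{prp}

\begin{dfn}
Suppose $D$ is a filtered $\vp$-module of rank $r$ over $E$, with Hodge jumps $\mu_1,\dots,\mu_r$. We say that $D$ is \emph{$q$-divisible} if there are elements $y_i\in\Fil^{\mu_i}(D[[x]])$, whose constant terms form a basis of $D$ adapted to its filtration, and a matrix $B\in\GL_r(\OO_E[[x]])$ such that
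\[\vp(y_i)=Q^{\mu_i}\sum_jB_{ji}y_j.\]
\end{dfn}

\begin{nul}
After a change of coordinate, $\Lambda=\ZZ_p[[q-1]]$ with $\vp(q)=q^p$, which explains the name. Setting $x=0$ gives a strongly divisible lattice in $D$. The existence of such a lattice is equivalent to weak admissibility \cite{Laf,FL}.
\end{nul}

\begin{thm}\label{thm:qdiv}
Every spherical filtered $\vp$-module is $q$-divisible, and in particular weakly admissible.
\begin{proof}
Suppose $D$ has coefficients in $E$ and is a $\QQ_p$-linear summand of $D(N)$. It is an $E$-linear summand of $D\otimes_{\QQ_p}E$, hence of $D(N)\otimes_{\QQ_p}E$. By Pr.~\ref{prp:isogeny}, there is an element $g\in\pi_0\End(N)\otimes\OO_E$ that acts on $D(N)\otimes E$ as a power of $p$ times a projector with kernel $D$.

Let $M$ be as in Pr.~\ref{prp:constant}. By Pr.~\ref{prp:free}, the double dual $M^{**}$ is a free Frobenius module. Let $F$ be the kernel of $g$ on $M^{**}\otimes\OO_E$. It is a Frobenius module, and it is reflexive, being the kernel of a map of free modules. By Pr.~\ref{prp:free} again, $F$ is free over $A$. It thus has depth $3$, so it is free over the regular ring $A\otimes\OO_E$.

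Since $\hA$ is flat and $M\otimes\hA$ is free, we have $M^{**}\otimes\hA=M\otimes\hA$. Therefore Pr.~\ref{prp:constant} identifies $(F\otimes\hA[1/t])_0$ with $D[[x]]$, compatibly with Frobenius and filtrations. Choose a homogeneous basis $b_i$ of $F$, with $|b_i|=2\mu_i$, and put $y_i=t^{\mu_i}b_i$. Reducing modulo $\beta$ shows that the constant terms of the $y_i$ form an adapted basis of $D$. The isomorphism $\vp^*F\cong F[1/t]$ says that the elements $t^{\mu_i}\vp(b_i)=Q^{-\mu_i}\vp(y_i)$ form a basis of the $\OO_E[[x]]$-module spanned by the $y_j$.
\end{proof}
\end{thm}

\section{Lifts to the sphere}\label{sec:lift}

\begin{cnstr}
Let $L=\bigoplus_{i=0}^wL^i$ be a finite free graded $\ZZ_p$-module, with $w\geq1$, and let $B\in\GL(L)$. Give $Y=\bigoplus_i\Sigma^{2i}L^i$ the trivial $\TT$-action. A $\ZZ_p$-linear equivariant map $Y\to Y^{tC_p}$ is the same as a $\ZZ_p$-linear map $Y\to Y^{t\TT}$. Let $Y(L,B)$ be the $\ZZ_p$-module in $\Cyc$ whose Frobenius sends $y\in L^i$ to
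\[\sum_jt^{j-i}(By)^j,\]
where $(By)^j$ is the component in $L^j$. Its filtered $\vp$-module is $L[1/p]$, with $\Fil^i=\bigoplus_{j\geq i}L^j[1/p]$ and with $\vp=p^iB$ on $L^i$. Every strongly divisible lattice with jumps in $[0,w]$ arises in this way, by splitting its filtration.
\end{cnstr}

\begin{lem}\label{lem:dualizable}
Let $R=\tau_{\leq k}\Sph$ with $0\leq k\leq\infty$. If $Y$ is an $R$-module in $\Cyc$ with $Y\otimes_R\ZZ_p\simeq Y(L,B)$, then $Y$ is a dualizable $R$-module in $\Cyc$.
\begin{proof}
The underlying $R$-module of $Y$ has finitely many cells, so it has a dual $Y^\vee$ with $\TT$-action. For a bounded below $R$-module $Z$ with $\TT$-action, consider
\[\theta_Z\colon Y\otimes_RZ^{tC_p}\to Y^{tC_p}\otimes_RZ^{tC_p}\to(Y\otimes_RZ)^{tC_p}.\]
If $Z$ is a $\ZZ_p$-module, then $\theta_Z$ is given by an invertible matrix over $\pi_*\ZZ_p^{tC_p}$, so it is an equivalence. A general $Z$ is the limit of the tower $Z\otimes_R\tau_{\leq n}R$, whose layers are increasingly connected $\ZZ_p$-modules. Both sides commute with this limit, so $\theta_Z$ is always an equivalence.

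By means of $\theta_{Y^\vee}$, the composite $R\to R^{tC_p}\to(Y\otimes_RY^\vee)^{tC_p}$ corresponds to a map $Y^\vee\to(Y^\vee)^{tC_p}$. This Frobenius makes the coevaluation cyclotomic. For $R$-modules $Z,Z'$ in $\Cyc$, the coevaluation then induces a map
\[\Hom_R(Y^\vee\otimes_RZ',Z)\to\Hom_R(Z',Y\otimes_RZ).\]
Compute both sides as equalizers, as in \ref{rec:NS}. On the first terms the map is the duality equivalence, and on the second terms it is the duality equivalence followed by $\theta_Z$. So it is an equivalence, and $Y$ is dualizable.
\end{proof}
\end{lem}

\begin{prp}\label{prp:obstruction}
If $Y(L,B)$ lifts to a module over $\tau_{\leq2w-1}\Sph$ in $\Cyc$, then it lifts to an object of $\Dbl$.
\begin{proof}
Suppose $Y$ is a lift to $R=\tau_{\leq k}\Sph$ with $k\geq2w-1$. Put $I=\Sigma^{k+2}\pi_{k+1}\Sph$. The ring $R'=\tau_{\leq k+1}\Sph$ is the pullback of two sections $d,d_0\colon R\to R\oplus I$, where $d_0$ is the zero section \cite[\S7.4.1]{HA}. Regard $d^*Y$ as an $R$-module through $d_0$. It sits in a fiber sequence
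\[Y\otimes_RI\to d^*Y\to Y.\]
By Lm.~\ref{lem:dualizable}, the boundary map is an element of $\pi_0\TC(Y^\vee\otimes_RY\otimes_R\Sigma I)$. The argument of $\TC$ is $(k+3-2w)$-connective, and $k+3-2w\geq2$. So this group vanishes by \ref{rec:NS}.

The sequence therefore splits. A section extends to a map $d_0^*Y\to d^*Y$, which is an equivalence since it is one after base change to $R$. Form the pullback $Y'=Y\times_{d^*Y}Y$, an $R'$-module in $\Cyc$. The map $Y'\otimes_{R'}R\to Y$ is an equivalence, because this can be checked on underlying spectra, where it is \cite[\S16.2]{SAG}.

By induction we get a tower of lifts with increasingly connected layers. Its limit $N\in\Cyc$ is computed on underlying spectra, and $N\otimes\ZZ_p\simeq Y(L,B)$. By Lm.~\ref{lem:dualizable}, $N$ is dualizable.
\end{proof}
\end{prp}

To apply this in large weights, we need some cyclotomic spectra to start from.

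\begin{cnstr}\label{cnstr:spheres}
Suppose given a finite set $J$, a permutation $\sigma$ of $J$, and a function $\mu\colon J\to\ZZ$. Let $\xi$ be the standard character of $\TT$, and let $\rho\colon\TT\to\TT$ be the $p$-th power map. For $j\in J$, the series
\[V_j=\sum_{k\geq0}\bigl(\mu(\sigma^{-k}j)-\mu(\sigma^{-k-1}j)\bigr)\bigl(\xi^{p^k}-1\bigr)\]
converges in $K^0(B\TT;\ZZ_p)=\ZZ_p[[\xi-1]]$. It satisfies
\[V_{\sigma j}=\bigl(\mu(\sigma j)-\mu(j)\bigr)(\xi-1)+\rho^*V_j.\]
The $J$-homomorphism $BU\to B\mathrm{SL}_1(\Sph_p)$ has a $p$-complete target, so it extends over the $p$-completion of $BU$. Hence $V_j$ defines a $p$-complete sphere $S^{V_j}$ of dimension $0$ with $\TT$-action. Put $S_j=\Sigma^{2\mu(j)}S^{V_j}$. Then
\[S_{\sigma j}\simeq S^{(\mu(\sigma j)-\mu(j))\xi}\otimes\rho^*S_j.\]
The cofiber of $S^0\to S^\xi$ is free, so smashing with a power of $S^\xi$ does not change the $C_p$-Tate construction. We obtain equivariant maps
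\[f_j\colon S_j\to(\rho^*S_j)^{hC_p}\to(\rho^*S_j)^{tC_p}\simeq S_{\sigma j}^{tC_p}.\]

Since $B\TT$ is simply connected, $S_j\otimes\ZZ_p$ is $\Sigma^{2\mu(j)}\ZZ_p$ with the trivial action. So over $\ZZ_p$ the map $f_j$ is multiplication by $u_jt^{\mu(\sigma j)-\mu(j)}$ for some $u_j\in\ZZ_p$. As $C_p$ acts trivially on $\rho^*S_j$, the $\ZZ_p^{tC_p}$-linearization of $f_j$ is an equivalence. Thus $u_j$ is a unit.
\end{cnstr}

\begin{dfn}
An element $B_0\in\GL(L)$ is \emph{monomial} if there is a decomposition $L=\bigoplus_{j\in J}L_j$, with each $L_j$ contained in some $L^{\mu(j)}$, such that $B_0L_j=L_{\sigma j}$ for a permutation $\sigma$ of $J$.
\end{dfn}

\begin{thm}\label{thm:lift}
Suppose $B\in\GL(L)$ is congruent modulo $p^{e(2w-1)}$ to a monomial element. Then $Y(L,B)\simeq N\otimes\ZZ_p$ for some $N\in\Dbl$.
\begin{proof}
Let $B_0$ be the monomial element. With the notation of Cnstr.~\ref{cnstr:spheres}, let $N_0$ be the sum over $j\in J$ of $\operatorname{rank}L_j$ copies of $S_j$. The maps $f_j$, combined with the matrices of $u_j^{-1}B_0\colon L_j\to L_{\sigma j}$, give $N_0$ a Frobenius $\vp_0$ with $N_0\otimes\ZZ_p\simeq Y(L,B_0)$.

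Put $R=\tau_{\leq2w-1}\Sph$, and consider the exact functor
\[H(Z)=\Hom_{\TT}\bigl(N_0,(N_0\otimes Z)^{tC_p}\bigr)\]
on bounded below spectra. We have $\pi_0H(\ZZ_p)=\End(L)$. The cokernel of $\pi_0H(R)\to\pi_0H(\ZZ_p)$ embeds in $\pi_{-1}H(\tau_{[1,2w-1]}\Sph)$, which is killed by $p^{e(2w-1)}$. So $B-B_0$ lifts to some $\psi\in\pi_0H(R)$. With the $R$-linear Frobenius $\vp_0+\psi$, the module $N_0\otimes R$ is a lift of $Y(L,B)$. Now apply Pr.~\ref{prp:obstruction}.
\end{proof}
\end{thm}

\begin{exm}
If $w\leq p-2$, then $e(2w-1)=0$, and the hypothesis is empty. So every weakly admissible filtered $\vp$-module with jumps in $[0,p-2]$ is spherical. Thus the Fontaine--Laffaille range \cite{FL} appears as the range below the first $p$-torsion in the stable stems.
\end{exm}

\section{Cusp forms}\label{sec:cusp}

We now make $q$-divisibility explicit in rank two.

\begin{ntn}
Put $z=x^{p-1}/p$, so that $Q/p=1+z$ and $\vp(z)=p^{p-1}z(1+z)^{p-1}$. Following \cite{BLZ}, put
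\[\Pi=\prod_{n\geq0}\bigl(\vp^n(Q)/p\bigr)^{(-1)^n}=\prod_{n\geq0}\bigl(1+\vp^n(z)\bigr)^{(-1)^n}\in\ZZ_p[[z]].\]
\end{ntn}

\begin{prp}\label{prp:ranktwo}
Suppose $D$ is $q$-divisible of rank two over $E$, with jumps $0$ and $w\geq1$. Suppose the trace $a$ of $\vp$ satisfies $v(a)>0$. Then
\[a\Pi^w\in\OO_E[[x]]+x^wE[[x]].\]
\begin{proof}
Let $y_0\in\Fil^0$ and $y_1\in\Fil^w$ be as in the definition, with matrix $B$. Setting $x=0$ gives $a=B_{00}(0)+p^wB_{11}(0)$. So $B_{00}$ is not a unit, and therefore $B_{01}$ is one. We may thus replace $y_0$ with $Q^{-w}\vp(y_1)$ without changing the lattice. Then
\[\vp(y_1)=Q^wy_0,\qquad\vp(y_0)=\alpha y_0-\delta y_1,\]
with $\alpha,\delta\in\OO_E[[x]]$. The determinant shows that $\delta$ is a unit.

Put $d=\delta(0)$ and $\gamma=\prod_{n\geq0}\vp^{2n}(\delta/d)$, a unit of $\OO_E[[x]]$. Replacing $y_1$ with $\gamma y_1$ and $y_0$ with $\vp(\gamma)y_0$ multiplies $\delta$ by $\vp^2(\gamma)/\gamma=d/\delta$. So we may assume that $\delta=d$.

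Let $y\in\Fil^wD$ be the constant term of $y_1$. Then $y$ and $\vp y$ form a basis of $D$, and $\vp^2y=a\vp y-dp^wy$. Work modulo $x^w$, an ideal that $\vp$ preserves. Since
\[\Fil^w(D[[x]])=E[[x]]\,y+x^wD[[x]],\]
we have $y_1\equiv gy$ for some $g\in E[[x]]$ with $g(0)=1$. Hence $y_0\equiv Q^{-w}\vp(g)\vp y$, and the equation for $\vp(y_0)$ becomes
\[\vp(Q)^{-w}\vp^2(g)\,(a\vp y-dp^wy)\equiv\alpha Q^{-w}\vp(g)\vp y-dgy.\]
The coefficient of $y$ gives $g\equiv(p/\vp(Q))^w\vp^2(g)$. Since $\vp^n(g)\to1$ modulo $x^w$, iteration yields
\[g\equiv\prod_{n\geq0}\bigl(p/\vp^{2n+1}(Q)\bigr)^w.\]
The coefficient of $\vp y$ then gives $\alpha\equiv a(Q/p)^wg/\vp(g)\equiv a\Pi^w$. But $\alpha$ is integral.
\end{proof}
\end{prp}

\begin{proof}[Proof of Theorem A]
(1) Let $y$ generate $\Fil^wD$. By weak admissibility, $\det\vp=dp^w$ for a unit $d$.

Suppose first that $v(a)>0$. If $y$ were an eigenvector, weak admissibility would force the other eigenvalue, and hence $a$, to be a unit. So $p^{-w}\vp y$ and $y$ form a basis of $D$. They span a strongly divisible $\OO_E$-lattice with
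\[B=\begin{pmatrix}a&1\\-d&0\end{pmatrix}.\]
If $v(a)\geq e(2w-1)$, this is congruent to a monomial element of the required kind, and Th.~\ref{thm:lift} applies.

Now suppose that $v(a)=0$. Let $y'$ be an eigenvector with unit eigenvalue. It does not lie in $\Fil^w$, by weak admissibility. For large $n$, the vectors $p^{-n}y'$ and $y$ span a strongly divisible lattice with triangular matrix $B$, and the off-diagonal entry tends to $0$ as $n$ grows. So Th.~\ref{thm:lift} applies again.

(2) Suppose $D$ is spherical and $v(a)>0$. Write $\Pi^w=\sum c_jz^j$ with $c_j\in\ZZ_p$. By Th.~\ref{thm:qdiv} and Pr.~\ref{prp:ranktwo},
\begin{equation}\label{eqn:coeff}
v(a)\geq j-v(c_j)\qquad\text{for }0\leq j\leq m.
\end{equation}
The series $\sum b_iz^i$ with $v(b_i)\geq i(p-1)/p$ for all $i$ form a closed subring of $\ZZ_p[[z]]$. This subring contains $\vp(z)$, which has degree $p$ and is divisible by $p^{p-1}$. By induction it contains $\vp^n(z)$ for every $n\geq1$. So it contains $(1+z)^w\Pi^{-w}$, which we write as $\sum b_iz^i$. Comparing coefficients of $z^m$, we get
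\[\binom wm=\sum_{i=0}^mb_ic_{m-i}.\]
Hence some $i$ satisfies $i(p-1)/p+v(c_{m-i})\leq v\bigl(\binom wm\bigr)$. Since $v(c_{m-i})\geq0$, the inequality \eqref{eqn:coeff} gives
\[v(a)\geq m-i-v(c_{m-i})\geq m-\frac p{p-1}\,v\Bigl(\binom wm\Bigr).\qedhere\]
\end{proof}

\begin{exm}\label{exm:two}
Suppose $p=2$ and $w$ is odd. Then $m=w-1$, and $\binom wm=w$ is odd. So a spherical $D$ as in Th.~A has $v(a)=0$ or $v(a)\geq w-1$.

For $\Delta$ we have $w=11$ and $\tau(2)=-24$. Thus $\Delta$ is not spherical at $2$. It is not spherical at $3$ either, since $\tau(3)=252$ has valuation $2$, while $m=5$ and $\binom{11}{5}=462$ has valuation $1$.
\end{exm}

\begin{rec}\label{rec:forms}
Let $f=\sum a_nq^n$ be a normalized cuspidal eigenform of level one and weight $k$, so that $k\geq12$ is even. Let $K$ be its coefficient field. We need the following.
\begin{enumerate}
\item For each prime $\lambda\mid2$ of $K$, the $\lambda$-adic representation of $f$ is crystalline at $2$. Its filtered $\vp$-module $D_{f,\lambda}$ has rank two over $K_\lambda$, with jumps $0$ and $k-1$, and $\vp$ has trace $a_2$ \cite{Sch,Sai}.
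\item Every complex conjugate of $a_2$ has absolute value at most $2^{(k+1)/2}$ \cite{Del,DelWeil}.
\item The algebraic integer $a_2$ lies in every prime above $2$ \cite{Hat}.
\item Modulo a prime above $5$, one has $a_2\equiv2^i+2^{k-1-i}$ for some integer $i$ \cite{Ser}.
\end{enumerate}
\end{rec}

\begin{proof}[Proof of Theorem B]
Suppose $\bigoplus_\lambda D_{f,\lambda}$ is spherical. Then so is each summand. By (1), (3), and Ex.~\ref{exm:two}, the number $a_2/2^{k-2}$ is an algebraic integer. By (2), all its conjugates have absolute value at most $2^{(5-k)/2}<1$. So $a_2=0$. By (4), this makes $-1$ an odd power of $2$ modulo $5$, which it is not.
\end{proof}

\begin{rec}\label{rec:KS}
Let $W$ be Deligne's smooth projective compactification of the tenth fiber power of the universal elliptic curve with full level $3$ structure \cite{Del,Sch}. It is defined over $\ZZ[1/3]$, and we regard it as a scheme over $\ZZ_2$. Translations, inversions, permutations of the factors, and $\GL_2(\ZZ/3)$ generate a finite group $G$ of automorphisms of $W$.

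Scholl's projector, composed with the average over $\GL_2(\ZZ/3)$, is an idempotent $\varepsilon\in\QQ[G]$ that cuts out the motive of $\Delta$. Thus $\varepsilon H^j(W_{\QQ_2},\Omega^i)$ has dimension one for $(i,j)=(11,0)$ and $(0,11)$, and it vanishes otherwise. By \cite{Del} and Katz--Messing \cite{KM}, the $\varepsilon$-part of the rational crystalline cohomology of $W_{\FF_2}$ lies in degree $11$, and Frobenius has trace $\tau(2)$ on it.
\end{rec}

\begin{rec}\label{rec:THH}
We need three facts about topological Hochschild homology.
\begin{enumerate}
\item The map $\Sph\to\THH(\ZZ_p)$ is a quasi-isogeny of cyclotomic spectra \cite[\S3]{AMMN}: each truncation of its cofiber in the cyclotomic $t$-structure is killed by a power of $p$. By the connectivity estimate of \ref{rec:NS}, it follows that $\TC(X)[1/p]\simeq\TC(X\otimes\THH(\ZZ_p))[1/p]$ for every $X\in\Cyc$.
\item There is a map of cyclotomic $E_\infty$-rings $\ZZ_p\to\THH(\FF_p)$ that induces an equivalence on $\TT$-Tate constructions \cite[\S IV.4]{NS}.
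\item For a smooth proper $\FF_p$-scheme, $\TP$ has a natural filtration whose $i$-th graded piece is crystalline cohomology shifted by $2i$. On the zeroth piece, the cyclotomic Frobenius is the crystalline Frobenius \cite{BMS}.
\end{enumerate}
\end{rec}

\begin{proof}[Proof of Theorem C]
Take $p=2$. The functor $\THH$ is symmetric monoidal and localizing. So a smooth and proper category over $\Sph_2$, or a dualizable localizing motive, has a dualizable $\THH$. Its underlying $\THH(\Sph_2)$-module is perfect, hence bounded below, and its completion is an object $N\in\Dbl$. Each situation excluded by the theorem makes $\THH(W)$ a retract of $N\otimes\THH(\ZZ_2)$ as a $\THH(\ZZ_2)$-module in $\Cyc$, at least after inverting $2$ in the groups of morphisms. Suppose that this is so.

Together with $\varepsilon$, the retraction defines an idempotent in
\[\pi_0\End_{\THH(\ZZ_2)}(N\otimes\THH(\ZZ_2))[1/2].\]
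By \ref{rec:THH}(1), applied to $X=N^\vee\otimes N$, it comes from an idempotent $\tilde\varepsilon\in\pi_0\End(N)[1/2]$. Let $D$ be the image of $\tilde\varepsilon$ on $D(\Sigma^{11}N)$. It is spherical by definition. We compute its Hodge jumps and its Frobenius by two different base changes.

Base change along $\THH(\ZZ_2)\to\ZZ_2$ gives
\[\mathrm{gr}^iD\cong\varepsilon\HH_{2i-11}(W_{\QQ_2}/\QQ_2).\]
By the Hochschild--Kostant--Rosenberg theorem and \ref{rec:KS}, $D$ has rank two, with jumps $0$ and $11$.

By \ref{rec:THH}(2) and Lm.~\ref{lem:perfect}, the map $(N\otimes\ZZ_2)^{t\TT}\to(N\otimes\THH(\FF_2))^{t\TT}$ is an equivalence, and it commutes with Frobenius. So base change along $\THH(\ZZ_2)\to\THH(\FF_2)$ identifies the $\vp$-module $D$ with $\varepsilon\TP_{-11}(W_{\FF_2})[1/2]$. By \ref{rec:THH}(3) and \ref{rec:KS}, this is $\varepsilon H^{11}_{\mathrm{crys}}(W_{\FF_2})[1/2]$.

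Thus $\vp$ has trace $-24$ on $D$, which has valuation $3$. By Ex.~\ref{exm:two}, the valuation must be $0$ or at least $10$. This contradiction proves the theorem.
\end{proof}

\end{document}
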